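\documentclass[11pt,reqno,a4paper]{report}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{innerthm}{Theorem}
\newenvironment{summarythm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
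\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{K-semistability of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
We prove that a product of two normal polarised pairs is K-semistable if and only if both factors are. The polarisations are arbitrary and the varieties may be singular. This extends the semistable case of Zhuang's product theorem from log Fano pairs to all polarised pairs.

The proof attaches to every log canonical polarised pair a family of convex functions on finite dimensional spaces of Hermitian inner products. We show that the smallest trace norm of their moment maps computes, in a limit, the worst normalised Donaldson--Futaki invariant of the pair. The construction is compatible with tensor products, and the product theorem follows.

\tableofcontents

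\chapter{Introduction}

\section{Introduction}
A product of two K\"ahler metrics of constant scalar curvature (cscK) again has constant scalar curvature. K-stability was designed as the algebraic counterpart of such metrics, so one expects it to be preserved by products too. The definition gives no hint of this. It asks for an inequality on every test configuration, and most test configurations of a product have nothing to do with its factors. For example, the deformation of $X\times X$ to the normal cone of the diagonal is governed by a valuation which is trivial on the function fields of both factors. Isopoussu pointed out this difficulty in \cite[Section 8.5]{Iso}, and asked for an algebraic proof that a product of cscK varieties is K-stable.

We solve the product problem for K-semistability, for all normal varieties and all polarisations of the factors. Our model is the proof that a tensor product of semistable tensors is semistable. By the theory of Kempf and Ness \cite{KN}, a tensor is semistable when its moment map can be made arbitrarily small, and this property visibly passes to tensor products. Convexity then takes care of all one parameter subgroups at once, including those which mix the factors.

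To imitate this argument we need a convex function whose slopes are Donaldson--Futaki invariants, and which makes sense on a singular variety. We construct a family of such functions on spaces of inner products. Each compares the sections of $L-\delta K_X$ with the sections of $L$, for a small number $\delta$. Its slopes are Donaldson--Futaki invariants multiplied by $\delta$, up to errors of higher order.

Chapter \ref{ch:review} recalls the language of test configurations and filtrations. Chapter \ref{ch:adjoint} is algebraic, and uses the minimal model program to relate the Donaldson--Futaki invariant to a difference of mean weights. Chapter \ref{ch:convex} is analytic, and realises this difference as the slope of a convex function. The two are combined in Chapter \ref{ch:products}.

We fall short of Isopoussu's request in two ways. The proof is not purely algebraic, since it uses positivity of direct images. It also concerns semistability only, and we do not prove the corresponding statements for K-stability or K-polystability.

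\section{Background}

\subsection{Products of Fano varieties}
A product formula for the stability threshold of Fano varieties was conjectured by Park and Won \cite{PW} and by Codogni and Patakfalvi \cite{CP}. Zhuang proved it and deduced the following result.

\begin{theorem}[\cite{Zhuang}]
A product of two $\QQ$-Fano varieties is K-semistable (respectively K-polystable, K-stable) if and only if both factors are.
\end{theorem}

The semistable case rests on the valuative criterion for anticanonical polarisations, which is not available for a general polarisation. Some restriction on the polarisation of the product is needed: Ross found K-unstable polarisations on products of smooth curves \cite{Ross}. These are not sums of polarisations of the factors.

\subsection{Smooth varieties}
The existence of cscK metrics on polarised manifolds is now characterised by uniform versions of K-stability, through the work of Chen and Cheng \cite{CC}, Boucksom and Jonsson \cite{BJ}, Darvas and Zhang \cite{DZ} and Trusiani \cite{Tru}. It follows that uniform K-stability is preserved by products of manifolds. The semistable statement for manifolds can also be extracted from these works. A K-semistable manifold is geodesically semistable \cite[Corollary 2.3]{TZ}, and one can take products of the twisted cscK metrics supplied by Chen and Cheng.

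This route depends on a priori estimates for a fourth order equation and on Trusiani's approximation theorem. We use neither. Our argument covers every K-semistable normal pair, including those whose singularities are log canonical but not log terminal.

\subsection{Quantised energies and balanced metrics}
Several ingredients of the proof have close precedents. Adding a small multiple of the log discrepancy to a non-Archimedean metric is the basic operation in the quantised K-energies of Darvas and Zhang \cite{DZ}. Papazachariou \cite{Pap} compared these energies with the Mabuchi functional on manifolds, using \cite{Tru}. Theorem \ref{thm:adjoint} is a comparison of the same kind. We obtain it by changing the polarisation and passing to a log canonical model, in the spirit of Li and Xu \cite{LX}.

The inner products of Chapter \ref{ch:convex} are twisted versions of Donaldson's canonically balanced metrics \cite{Don09}. The idea of propagating positivity along an iteration which converges to them goes back to Tsuji \cite{Tsuji} and Berman \cite{Berman}. Convex quantisations of the K-energy and of the Ding functional were studied by Berndtsson \cite{Bern} and by Rubinstein, Tian and Zhang \cite{RTZ}. The behaviour of moment maps under tensor products is exploited in \cite{CVZ}.

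\section{Notation and conventions}
\begin{itemize}\itemsep1pt
\item A \emph{polarised pair} $(X,\Delta;L)$ consists of a normal complex projective variety $X$ of dimension $n\geq1$, an effective $\QQ$-divisor $\Delta$ such that $K=K_X+\Delta$ is $\QQ$-Cartier, and an ample $\QQ$-Cartier divisor $L$.
\item $V=L^n$ and $\kappa=-nK\cdot L^{n-1}/V$.
\item $L_\delta=L-\delta K$, where $\delta>0$ is rational and small enough for $L_\delta$ to be ample. Thus $L_\delta^n=V(1+\delta\kappa+O(\delta^2))$.
\item $\Xdiv$ consists of the trivial valuation and the valuations $c\ord_E$, where $c\in\QQ_{>0}$ and $E$ is a prime divisor over $X$.
\item $A\colon\Xdiv\to\QQ$ is the log discrepancy of $(X,\Delta)$. The pair is \emph{log canonical} (lc) if $A\geq0$.
\item $\tau$ is the coordinate on $\AA^1$, and $\|\cdot\|_1$ is the trace norm of a Hermitian matrix.
\item A statement holds for \emph{sufficiently divisible} $k$ if it holds for all multiples of some positive integer. Limits in $k$ and $l$ are taken in this sense.
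\item The \emph{product} of two polarised pairs is $X_1\times X_2$ with boundary $p_1^*\Delta_1+p_2^*\Delta_2$ and polarisation $p_1^*L_1+p_2^*L_2$.
\end{itemize}

\section{Statements of selected results}

\begin{summarythm}{A}[Theorem \ref{thm:product}, Section \ref{sec:products}]
The product of two polarised pairs is K-semistable if and only if both pairs are K-semistable.
\end{summarythm}

This is a special case of a quantitative statement. The \emph{instability} $\iota(X,\Delta;L)\geq0$ of a polarised pair is the supremum of $-M/\|\varphi\|$ over its test configurations (Definition \ref{def:iota}). Here $M$ is the homogeneous version of the Donaldson--Futaki invariant and $\|\varphi\|$ is the supremum norm. The instability vanishes exactly when the pair is K-semistable.

\begin{summarythm}{B}[Theorem \ref{thm:product}, Section \ref{sec:products}]
Let $\iota_1$ and $\iota_2$ be the instabilities of two lc polarised pairs, and let $\iota$ be that of their product. Then
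\[
\max(\iota_1,\iota_2)\leq\iota\leq\iota_1+\iota_2 .
\]
\end{summarythm}

Given $\delta$ and integers $k$ and $l$, we associate a traceless Hermitian matrix $\Lambda_{\delta,k,l}(H)$ to every inner product $H$ on $H^0(X,kL_\delta)$. It is given by the explicit formula \eqref{eq:moment} and plays the role of a moment map.

\begin{summarythm}{C}[Theorem \ref{thm:moment}, Section \ref{sec:moment}]
Let $(X,\Delta;L)$ be an lc polarised pair and let $\varepsilon>0$. For all sufficiently small $\delta$, all sufficiently divisible $k$ (depending on $\delta$) and all sufficiently divisible $l$ (depending on $\delta$ and $k$), we have
\[
\Big|\,\frac1\delta\inf_H\|\Lambda_{\delta,k,l}(H)\|_1-\iota(X,\Delta;L)\Big|\leq\varepsilon .
\]
\end{summarythm}

\chapter{A review of K-stability}\label{ch:review}
This chapter fixes our conventions, which follow Boucksom, Hisamoto and Jonsson \cite{BHJ}, and records two facts about mean weights of filtrations.

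\section{Test configurations}
Test configurations $(\cX,\cL)$ are normal, and $\cL$ is a relatively ample $\QQ$-line bundle. A bar denotes the canonical compactification over $\PP^1$, and $\Delta_\cX$ is the closure of $\Delta\times\GG_m$. Put
\begin{equation}\label{eq:M}
e=\frac{\bar\cL^{n+1}}{(n+1)V},\qquad
M(\cX,\cL)=\frac{(K_{\bar\cX/\PP^1}+\Delta_{\cX}+\cX_{0,\mathrm{red}}-\cX_0)\cdot\bar\cL^n}{V}+\kappa e .
\end{equation}
The number $M$ is the non-Archimedean Mabuchi functional. It equals the Donaldson--Futaki invariant, suitably normalised, when $\cX_0$ is reduced. It is unchanged by adding a multiple of $\cX_0$ to $\cL$. The same formula gives the same value on the pullback of $\cL$ to a higher test configuration.

\begin{proposition}[{\cite[Proposition 8.2, Theorem 9.1]{BHJ}, \cite{Odaka}}]\label{prop:lc}
A polarised pair is K-semistable if and only if $M\geq0$ on all its test configurations. A K-semistable pair is log canonical.
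\end{proposition}

By a \emph{model} we mean a normal variety $\cZ$ with a $\GG_m$-equivariant projective birational morphism $\rho\colon\cZ\to X\times\AA^1$. Over $\GG_m$ it is a product $X'\times\GG_m$, and we allow $X'\neq X$. We also write $\rho$ for the induced map from $\bar\cZ$ to $X$.

Every $v\in\Xdiv$ has a unique $\GG_m$-invariant extension $w_v$ to $\CC(X)(\tau)$ with $w_v(\tau)=1$. If $\cZ_0=\sum b_EE$, then $b_E^{-1}\ord_E=w_{v_E}$ for some $v_E\in\Xdiv$. A $\QQ$-Cartier divisor $D$ supported on $\cZ_0$ defines a bounded function
\[
\varphi_D(v)=w_v(D)\qquad(v\in\Xdiv).
\]
Let $\Delta'_\cZ$ be the closure of the crepant pullback of $\Delta\times\GG_m$, and set $D_A=\sum b_EA(v_E)E$. By \cite[Proposition 4.11]{BHJ}, the log discrepancy of $w_v$ for the pair $(X\times\AA^1,\Delta\times\AA^1+X\times\{0\})$ is $A(v)$. Hence
\begin{equation}\label{eq:discrepancy}
K_{\bar\cZ/\PP^1}+\Delta'_\cZ+\cZ_{0,\mathrm{red}}-\cZ_0=\rho^*K+D_A .
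\end{equation}

If a model $\cZ$ dominates a test configuration $(\cX,\cL)$, then $\bar\cL$ pulls back to $b=\rho^*L+D$ with $D$ supported on $\cZ_0$. We call $\varphi=\varphi_D$ the \emph{function} of the test configuration. The projection formula gives
\begin{equation}\label{eq:chentian}
M(\cX,\cL)=\frac{D_A\cdot b^n+\rho^*K\cdot b^n}{V}+\kappa e .
\end{equation}

\begin{definition}\label{def:iota}
Write $\|\varphi\|=\sup|\varphi|$. The \emph{instability} of $(X,\Delta;L)$ is
\[
\iota=\iota(X,\Delta;L)=\sup\frac{-M(\cX,\cL)}{\|\varphi\|},
\]
where the supremum is over test configurations with $\varphi\neq0$.
\end{definition}

Constant functions show that $\iota\geq0$. So $\iota=0$ if and only if the pair is K-semistable.

It is enough to take the supremum over test configurations which dominate $X\times\AA^1$. Indeed, on the normalised graph of $\cX\dashrightarrow X\times\AA^1$, the bundle $(1-\epsilon)\cL+\epsilon\rho^*L$ is relatively ample for rational $\epsilon\in(0,1)$. Its function is $(1-\epsilon)\varphi$, and $M$ is continuous in $\epsilon$.

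\section{Filtrations and their mean weights}
We describe a filtration of a finite dimensional vector space by its weight function $\chi$, so that the sets $\{\chi\geq\lambda\}$ are subspaces. There is a \emph{diagonalising} basis $(s_i)$, meaning that $\chi(\sum a_is_i)=\min_{a_i\neq0}\chi(s_i)$. Given an inner product, the basis can be chosen orthonormal. We write $\chi_i=\chi(s_i)$ for the weights and $\langle\chi\rangle$ for their mean.

Let $P$ be an ample $\QQ$-Cartier divisor. If $kP$ is base point free, a filtration $\chi$ of $H^0(X,kP)$ defines a function
\[
\varphi_\chi(v)=\frac1k\max_{s\neq0}\big(\chi(s)-v(s)\big)=\frac1k\max_i\big(\chi_i-v(s_i)\big),
\]
whose values lie between $\min\chi_i/k$ and $\max\chi_i/k$. Conversely, a function $f$ on $\Xdiv$ defines filtrations
\[
\chi_{f,l}(s)=\inf_{v\in\Xdiv}\big(v(s)+lf(v)\big)\qquad(s\in H^0(X,lP)).
\]
These are superadditive under multiplication of sections. We only use $f=\varphi$ and $f=\varphi+\delta A$, with $\varphi$ bounded and $(X,\Delta)$ lc. In both cases
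\begin{equation}\label{eq:bounded}
l\inf\varphi\leq\chi_{f,l}\leq l\sup\varphi ,
\end{equation}
the upper bound coming from the trivial valuation.

The following uniform estimate is a variant of one due to Blum and Jonsson \cite{BlJ}. We prove it in the Appendix.

\begin{lemma}\label{lem:monotone}
Given $\eta>0$, the following holds for sufficiently divisible $l$ and every $j\geq1$. Let $\chi$ and $\chi'$ be filtrations of $H^0(X,lP)$ and $H^0(X,jlP)$ with $|\chi|\leq l$ and $|\chi'|\leq jl$. Suppose that $\chi'(s_1\cdots s_j)\geq\sum\chi(s_i)$ for all nonzero $s_1,\dots,s_j$. Then
\[
\frac{\langle\chi'\rangle}{jl}\geq\frac{\langle\chi\rangle}{l}-\eta .
\]
\end{lemma}

It follows that the limit
\[
S_P(f)=\lim_l\frac{\langle\chi_{f,l}\rangle}{l}
\]
exists. Clearly $S_P(f+c)=S_P(f)+c$, and $S_P$ is $1$-Lipschitz for the supremum norm. Replacing $f$ by $v\mapsto df(v/d)$ multiplies $S_P(f)$ by $d$, and this operation fixes $A$.

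\begin{lemma}\label{lem:volume}
Let $\cZ$ be a model and $D$ an effective $\QQ$-Cartier divisor supported on $\cZ_0$. Then $\chi_{\varphi_D,l}(s)=\min_E\big(v_E(s)+l\varphi_D(v_E)\big)$, where $E$ runs over the components of $\cZ_0$, and
\[
S_P(\varphi_D)=\frac{\vol_{\bar\cZ}(\rho^*P+D)}{(n+1)P^n}.
\]
\end{lemma}
\begin{proof}
The divisor $\rho^*\operatorname{div}(s)-\lambda\cZ_0+lD$ is effective if and only if $\lambda\leq v_E(s)+l\varphi_D(v_E)$ for all $E$. In that case, applying $w_v$ gives $\lambda\leq v(s)+l\varphi_D(v)$ for all $v$. This proves the first claim.

The sections of $l(\rho^*P+D)$ on $\bar\cZ$ are therefore spanned by the $\tau^{-\lambda}s$ with $\lambda\in\ZZ$ and $0\leq\lambda\leq\chi_{\varphi_D,l}(s)$. The dimension of this space is the sum of the weights, up to $O(l^n)$.
\end{proof}

Let $(\cX,\cL)$ be a test configuration with function $\varphi$, and let $l$ be sufficiently divisible. Then $H^0(\cX,l\cL)$ is spanned by the $\tau^{-\lambda}s$ with $\lambda\leq\chi_{\varphi,l}(s)$, and these sections generate $l\cL$. Thus $\varphi$ is the function of the filtration $\chi_{\varphi,l}$. If $\varphi\geq0$, the sections with $\lambda\geq0$ generate $l\bar\cL$, so $\bar\cL$ is nef. After adding a constant, Lemma \ref{lem:volume} shows that $e=S_L(\varphi)$.

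\begin{lemma}
The instability of an lc polarised pair is finite.
\end{lemma}
\begin{proof}
By a base change we may rescale $\varphi$ and $M$ by the same factor, and we may add constants to $\varphi$. So it is enough to bound $M/c$ from below when $0\leq\varphi\leq c$. In \eqref{eq:chentian} we then have $D_A\cdot b^n\geq0$ and $0\leq e\leq c$. The classes $b$ and $\rho^*L+c\cZ_0$ are nef, and the second minus the first is effective. Hence $0\leq\rho^*P\cdot b^n\leq nc\,P\cdot L^{n-1}$ for ample $P$. Now write $K$ as a difference of ample divisors.
\end{proof}

\chapter{Adjoint filtrations}\label{ch:adjoint}
From here until Section \ref{sec:products}, we fix an lc polarised pair $(X,\Delta;L)$. Since $L=L_\delta+\delta K$, a function $\varphi$ attached to $L_\delta$ has a natural adjoint $\varphi+\delta A$ attached to $L$. This chapter shows that the resulting change in mean weight detects the instability.

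\begin{theorem}\label{thm:adjoint}
\begin{enumerate}[(i)]
\item Let $(\cX,\cL)$ be a test configuration for $(X,L)$ which dominates $X\times\AA^1$, with function $\varphi$. There is a constant $C_\varphi$ such that, for small $\delta$,
\[
S_L(\varphi+\delta A)-S_{L_\delta}(\varphi)\leq\delta M(\cX,\cL)+C_\varphi\delta^2 .
\]
\item There are constants $C,\delta_0>0$, depending only on $(X,\Delta;L)$, with the following property. If $\delta<\delta_0$, $kL_\delta$ is base point free and $\chi$ is a filtration of $H^0(X,kL_\delta)$ with $|\chi|\leq k$, then
\[
S_L(\varphi_\chi+\delta A)-S_{L_\delta}(\varphi_\chi)\geq-\delta\iota-C\delta^2 .
\]
\end{enumerate}
\end{theorem}

\section{The upper bound}
Call a model $\cZ$ \emph{log smooth} if it is smooth, and $\cZ_0$, the strict transform of $\Delta\times\AA^1$ and the horizontal exceptional divisors together have simple normal crossing support.

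\begin{lemma}\label{lem:logsmooth}
Let $\cZ$ be a log smooth model and $D$ an effective $\QQ$-divisor supported on $\cZ_0$. Then $\varphi_D+\delta A$ and $\varphi_{D+\delta D_A}$ define the same filtrations.
\end{lemma}
\begin{proof}
By \eqref{eq:discrepancy}, the log discrepancy of $w_v$ for $(\cZ,\Delta'_\cZ+\cZ_{0,\mathrm{red}})$ is $A(v)-\varphi_{D_A}(v)$. This pair is log smooth with coefficients at most $1$. So $A\geq\varphi_{D_A}$, with equality at every $v_E$. The claim follows from the first part of Lemma \ref{lem:volume}.
\end{proof}

We need one standard inequality. Let $b$ be nef and big, and $D'$ big, on a projective variety of dimension $n+1$. Fujita approximation and the Khovanskii--Teissier inequality \cite[Sections 11.4 and 1.6]{Laz} give
\begin{equation}\label{eq:KT}
\vol(D')\leq b^{n+1}\Big(\frac{D'\cdot b^n}{b^{n+1}}\Big)^{n+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:adjoint}(i)]
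Adding a constant, we may assume that $\varphi\geq1$. Choose a log smooth model dominating $\cX$, and let $b=\rho^*L+D$ be the pullback of $\bar\cL$. It is nef, and $b^{n+1}=(n+1)Ve>0$. Lemmas \ref{lem:volume} and \ref{lem:logsmooth} and inequality \eqref{eq:KT} give
\[
S_L(\varphi+\delta A)=\frac{\vol(b+\delta D_A)}{(n+1)V}\leq e+\delta\,\frac{D_A\cdot b^n}{V}+O(\delta^2).
\]
For small $\delta$, the pair $(\cX,\cL-\delta\rho^*K)$ is a test configuration for $(X,L_\delta)$ with the same function $\varphi$. Hence
\[
S_{L_\delta}(\varphi)=\frac{(b-\delta\rho^*K)^{n+1}}{(n+1)L_\delta^n}=e-\delta\Big(\frac{\rho^*K\cdot b^n}{V}+\kappa e\Big)+O(\delta^2).
\]
Subtract and use \eqref{eq:chentian}.
\end{proof}

\section{The lower bound}
The point of the lower bound is that the adjoint filtration comes from a genuine test configuration of $(X,L)$. We deduce this from the following theorem.

\begin{theorem}[{\cite[Theorem 1.1]{HX}}]\label{thm:HX}
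Let $(Z,B)$ be a dlt pair with rational boundary, projective over a normal variety $T$. Suppose that $(Z,B)$ has a good minimal model over a dense open subset $T^0\subset T$, and that every stratum of $\lfloor B\rfloor$ meets the preimage of $T^0$. Then $(Z,B)$ has a good minimal model over $T$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:adjoint}(ii)]
By Lipschitz continuity we may assume that the weights are rational. Add $2k$ to them and multiply by a sufficiently divisible integer $d$. The weights are now integers, and $\varphi=\varphi_\chi$ takes values in $[d,3d]$. We must show that
\begin{equation}\label{eq:goal}
S_{L_\delta}(\varphi)\leq S_L(\varphi+\delta A)+d(\delta\iota+C\delta^2).
\end{equation}

\emph{Step 1: a semistable model.} Let $(s_i)$ diagonalise $\chi$. Choose a log smooth model $\cZ$ on which the sections $\tau^{-\chi_i}s_i$ generate a line bundle $k(\rho^*L_\delta+D)$. Then $D$ is supported on $\cZ_0$ and $\varphi_D=\varphi$. Increasing $d$ amounts to a base change. So by equivariant semistable reduction \cite[Theorem 7.17]{KM}, \cite[Lemma 5]{LX}, we may assume that $\cZ_0$ is reduced. The divisor $a=\rho^*L_\delta+D$ is semiample on $\bar\cZ$, because the weights are nonnegative. By Lemma \ref{lem:volume},
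\[
a^{n+1}=(n+1)L_\delta^n\,S_{L_\delta}(\varphi).
\]

Let $\Delta_\cZ$ be the strict transform of $\Delta\times\AA^1$ plus the reduced horizontal exceptional divisor. As $(X,\Delta)$ is lc, the divisor $\Xi=\Delta_\cZ-\Delta'_\cZ$ is effective and exceptional. By \eqref{eq:discrepancy},
\begin{equation}\label{eq:adjointdivisor}
D':=a+\delta(K_{\bar\cZ/\PP^1}+\Delta_\cZ)=\rho^*L+D+\delta D_A+\delta\Xi .
\end{equation}
The divisor $\Xi$ does not affect sections. So by Lemma \ref{lem:logsmooth}, the space $H^0(\cZ,lD')$ is spanned by the $\tau^{-\lambda}s$ with $\lambda\leq\chi_{\varphi+\delta A,l}(s)$.

\emph{Step 2: the log canonical model.} Choose a general effective divisor $\Gamma\sim_\QQ\delta^{-1}a$ on $\cZ$ with small coefficients. The pair $(\cZ,\Delta_\cZ+\Gamma)$ is log smooth, and its log canonical class is $\delta^{-1}D'$. The strata of $\lfloor\Delta_\cZ\rfloor$ dominate $\AA^1$, since $\Delta_\cZ+\cZ_0$ has simple normal crossings.

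Over $\GG_m$ the log canonical class is $\delta^{-1}\rho^*L+\Xi$. A minimal model program over $X\times\GG_m$ contracts $\Xi$ and terminates \cite[Theorem 3.4]{Birkar}. Since $L$ is ample, the result is a good minimal model over $\GG_m$.

By Theorem \ref{thm:HX}, the ring $\bigoplus_lH^0(\cZ,lD')$ is finitely generated. Its Proj is the log canonical model $\cY$ of $(\cZ,\Delta_\cZ+\Gamma)$ over $\AA^1$. Thus $\cY$ is normal, the map $\cZ\dashrightarrow\cY$ is a birational contraction, and $D'$ pushes forward to a relatively ample $\QQ$-Cartier divisor $\cL$. The group $\GG_m$ acts on the ring, and $\cY$ is $X\times\GG_m$ over $\GG_m$. So $(\cY,\cL)$ is a test configuration for $(X,L)$, and its central fibre is reduced.

Its filtration is $\lfloor\chi_{\varphi+\delta A,l}\rfloor$. By \eqref{eq:bounded}, its function takes values in $[d,3d]$. Consequently $\bar\cL$ is nef, and
\[
e:=\frac{\bar\cL^{n+1}}{(n+1)V}=S_L(\varphi+\delta A)\in[d,3d].
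\]
Subtracting $2d$ from the function, we also see that $M(\cY,\cL)\geq-d\iota$.

\emph{Step 3: intersection numbers.} Pull $a$ and $\bar\cL$ back to a common resolution of $\bar\cZ$ and $\bar\cY$. Since $\cY$ extracts no divisors, \eqref{eq:adjointdivisor} shows that $a$ pushes forward to $\bar\cL-\delta(K_{\bar\cY/\PP^1}+\Delta_\cY)$ on $\bar\cY$. By \eqref{eq:M},
\[
\frac{a\cdot\bar\cL^n}{\bar\cL^{n+1}}=1-\delta\,\frac{M(\cY,\cL)-\kappa e}{(n+1)e}\leq1+\frac{\delta}{n+1}\Big(\kappa+\frac{d\iota}{e}\Big).
\]
The left hand side is nonnegative, and \eqref{eq:KT} gives
\[
S_{L_\delta}(\varphi)\leq e\,\frac{V}{L_\delta^n}\Big(1+\frac{\delta}{n+1}\Big(\kappa+\frac{d\iota}{e}\Big)\Big)^{n+1}=e\Big(1+\delta\frac{d\iota}{e}+O(\delta^2)\Big).
\]
As $d/e\in[1/3,1]$, the implied constant depends only on the polarised pair. This proves \eqref{eq:goal}.
\end{proof}

\chapter{A convex function on inner products}\label{ch:convex}
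Fix $\delta$, $k$ and $l$ such that $m=\delta l$ is an integer with $m\geq2$, the divisors $kL_\delta$, $lL$ and $mK$ are Cartier, and $kL_\delta$ is very ample. Let $N\subset X$ be the union of the centres of the nontrivial valuations in $\Xdiv$ with $A(v)=0$. This is the non-klt locus, a proper closed subset. Put
\[
U=H^0(X,kL_\delta),\qquad W=\{u\in H^0(X,lL):u|_N=0\}.
\]
The codimension of $W$ in $H^0(X,lL)$ is $O(l^{n-1})$, and we assume that $W\neq0$.

Let $H$ be an inner product on $U$, with an orthonormal basis $(s_i)$, and let $\chi_i$ be real numbers. The \emph{geodesic} $H_t$ is the inner product for which $(e^{t\chi_i/2}s_i)$ is orthonormal. It determines the filtration $\chi$ diagonalised by $(s_i)$ with weights $\chi_i$. We write $\xi$ for the self-adjoint operator with $\xi s_i=\chi_is_i$.

\begin{theorem}\label{thm:convex}
The function $\cF$ of Definition \ref{def:F} is of class $C^1$ on the space of inner products on $U$. Along every geodesic it has the following properties.
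\begin{enumerate}[(i)]
\item $\dfrac{d}{dt}\Big|_{t=0}\cF(H_t)=\dfrac1k\tr\big(\xi\Lambda(H)\big)$, where $\Lambda$ is given by \eqref{eq:moment}.
\item $\cF(H_t)$ is convex in $t$.
\item $\displaystyle\lim_{t\to\infty}\frac{\cF(H_t)}t=\frac{\langle\chi^\sharp|_W\rangle}{l}-\frac{\langle\chi\rangle}{k}$, where $\chi^\sharp=\chi_{\varphi_\chi+\delta A,\,l}$.
\end{enumerate}
\end{theorem}

\section{Twisted balanced inner products}
Choose continuous Hermitian metrics on $L_\delta$ and $K$, and give $L=L_\delta+\delta K$ the induced metric. The metric on $K$ determines a measure $\mu$ on $X$. If $\theta$ is a local generator of $mK$, viewed as a meromorphic pluricanonical form on the smooth locus, then $\mu=|\theta\wedge\bar\theta|^{1/m}/|\theta|^{2/m}$. Take a log resolution, with local coordinates in which the crepant boundary is supported on the hyperplanes $\{z_j=0\}$. There the density of $\mu$ is comparable to
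\begin{equation}\label{eq:density}
\prod_j|z_j|^{2(A_j-1)},
\end{equation}
where $A_j\geq0$ is the log discrepancy of $\{z_j=0\}$. Hence $\int|u|^{2/m}d\mu<\infty$ for every $u\in W$.

Let $H$ and $G$ be inner products on $U$ and $W$, with orthonormal bases $(s_i)$ and $(u_j)$. Define
\[
B_H=\sum|s_i|^2,\qquad C_G=\sum|u_j|^2,\qquad\mu_H=B_H^{-1/(\delta k)}\mu .
\]
The function $B_H$ is continuous and positive. The measure $C_G^{1/m}\mu_H$ is finite and does not depend on the chosen metrics. Since $|u|^2\leq G(u,u)\,C_G$, the formula
\[
T_H(G)(u,u)=\dim W\int_X|u|^2\,C_G^{\frac1m-1}\,d\mu_H
\]
defines an inner product on $W$.

Let $d(G,G')$ be the least $c\geq0$ such that $e^{-c}G\leq G'\leq e^cG$. This is a complete metric on the space of inner products. Directly from the definition,
\begin{equation}\label{eq:contraction}
d\big(T_H(G),T_{H'}(G')\big)\leq\Big(1-\frac1m\Big)d(G,G')+\frac{1}{\delta k}d(H,H').
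\end{equation}
So $T_H$ has a unique fixed point $G_H$. It depends continuously on $H$, and the iterates of $T_H$ converge to it locally uniformly in $H$. Taking the trace of the fixed point equation shows that
\[
\nu_H=C_{G_H}^{1/m}\mu_H
\]
is a probability measure.

\begin{definition}\label{def:F}
With determinants taken in fixed bases, put
\[
\cF(H)=\frac{\log\det H}{k\dim U}-\frac{\log\det G_H}{l\dim W}.
\]
The \emph{moment map} $\Lambda(H)=\Lambda_{\delta,k,l}(H)$ is given in an $H$-orthonormal basis by
\begin{equation}\label{eq:moment}
\Lambda(H)=R(H)-\frac{I}{\dim U},\qquad R(H)_{ij}=\int_X\frac{\langle s_j,s_i\rangle}{B_H}\,d\nu_H .
\end{equation}
\end{definition}

The matrix $R(H)$ is positive semidefinite and has trace one.

\begin{proof}[Proof of Theorem \ref{thm:convex}(i)]
Consider the function
\[
\cG(H,G)=\frac{\log\det H}{k\dim U}-\frac{\log\det G}{l\dim W}-\delta\log\int_XC_G^{1/m}d\mu_H .
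\]
Along a geodesic $G_t$ with weights $\zeta_j$ we have $C_{G_t}=\sum e^{t\zeta_j}|u_j|^2$. So $\cG$ is concave in $t$, by H\"older's inequality. At $G=G_H$ its derivative is
\[
\frac1l\sum_j\zeta_j\Big(\frac1{\dim W}-\int_X\frac{|u_j|^2}{C_{G_H}}\,d\nu_H\Big),
\]
which vanishes by the fixed point equation. Hence $\cF(H)=\cG(H,G_H)=\max_G\cG(H,G)$. Therefore
\[
\cG(H',G_H)-\cG(H,G_H)\leq\cF(H')-\cF(H)\leq\cG(H',G_{H'})-\cG(H,G_{H'}).
\]
The partial derivative $\partial_H\cG$ is continuous in $(H,G)$, and $G_H$ is continuous in $H$. It follows that $\cF$ is $C^1$, with derivative $\partial_H\cG(H,G_H)$. Finally, $B_{H_t}=\sum e^{t\chi_i}|s_i|^2$, so the derivative along $H_t$ is
\[
\frac1k\Big(\int_X\frac{\sum\chi_i|s_i|^2}{B_H}\,d\nu_H-\langle\chi\rangle\Big)=\frac1k\tr\big(\xi\Lambda(H)\big).\qedhere
\]
\end{proof}

\section{Convexity}
Let $G(z)$, $z\in\CC$, be a continuous family of inner products on a vector space. We call it \emph{positive} if the logarithm of the dual norm of every local holomorphic family of linear functionals is subharmonic. In that case $-\log\det G(z)$ is subharmonic \cite[Proposition 25.1]{HPS}. We use the following special case of positivity of direct images.

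\begin{theorem}[\cite{BP,PT}, {\cite[Theorem 21.1]{HPS}}]\label{thm:BP}
Let $X'$ be a projective manifold and $Q$ a line bundle on $X'$. Let $e^{-\Phi}$ be a singular metric on the pullback of $Q$ to $X'\times\CC$, with plurisubharmonic local weights. Assume that $\Phi_z-\Phi_0$ is bounded, locally uniformly in $z$. The space of sections of $K_{X'}+Q$ which are square integrable for $\Phi_z$ is then independent of $z$. If the $L^2$ inner products on this space are continuous in $z$, they form a positive family.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:convex}(ii)]
Put $H(z)=H_{\operatorname{Re}z}$. We claim that $T_{H(z)}(G(z))$ is a positive family whenever $G(z)$ is.

Let $\pi\colon X'\to X$ be a log resolution, and write $K_{X'}+\Delta'=\pi^*K$. The negative part of $\Delta'$ is exceptional. Let $E$ be its round up, so that $\Theta=\Delta'+E$ is effective. Consider the line bundle
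\[
Q=\pi^*(lL)+E-K_{X'}\ \sim_\QQ\ \Big(1-\frac1m\Big)\pi^*(lL)+\frac1{\delta k}\pi^*(kL_\delta)+\Theta .
\]
Give it the metric with local weights
\[
\Phi=\Big(1-\frac1m\Big)\log C_{G(z)}+\frac1{\delta k}\log B_{H(z)}+\log|s_\Theta|^2 ,
\]
where all sections are now expressed in local frames and $s_\Theta$ is the canonical section of $\Theta$.

Each term is plurisubharmonic on $X'\times\CC$. For the second, note that $B_{H(z)}=\sum|e^{z\chi_i/2}s_i|^2$. For the first, $C_{G(z)}(x)$ is the squared dual norm of evaluation at $x$. A complex line in a coordinate chart is either contained in a slice $z=\text{constant}$ or parametrised by $z$, and on both kinds of line $\log C_{G(z)}(x)$ is subharmonic.

As $E$ is effective and exceptional, $H^0(X',K_{X'}+Q)=H^0(X,lL)$. The squared $L^2$ norm of $u$ is $\int|u|^2C_{G(z)}^{1/m-1}d\mu_{H(z)}$. This is finite for $u\in W$. If it is finite, then $\int|u|^2d\mu<\infty$ because $C_{G(z)}$ is bounded, so $u$ vanishes on $N$ by \eqref{eq:density}. Thus the space of square integrable sections is exactly $W$. The inner products are continuous in $z$ by \eqref{eq:contraction}, and the claim follows from Theorem \ref{thm:BP}.

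Now start from a constant family and iterate. We obtain positive families which converge locally uniformly to $G_{H(z)}$. Hence $-\log\det G_{H(z)}$ is subharmonic. It depends only on $t=\operatorname{Re}z$, so it is convex in $t$. The function $\log\det H_t$ is affine.
\end{proof}

\section{The slope at infinity}
We first compare $G_H$ with an explicit integral. For $u\in W$, set
\[
q_H(u)=\Big(\int_X|u|^{2/m}d\mu_H\Big)^m .
\]

\begin{lemma}\label{lem:compare}
We have $q_H(u)\leq G_H(u,u)\leq(\dim W)^m\,q_H(u)$.
\end{lemma}
\begin{proof}
Normalise $G_H(u,u)=1$, so that $|u|^2\leq C_{G_H}$. Then $\int|u|^{2/m}d\mu_H\leq\nu_H(X)=1$. The fixed point equation gives
\[
1=\dim W\int_X|u|^2C_{G_H}^{\frac1m-1}d\mu_H\leq\dim W\int_X|u|^{2/m}d\mu_H .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}(iii)]
Write $\varphi=\varphi_\chi$ and
\[
g_v(u)=v(u)+l\varphi(v)+mA(v),
\]
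so that $\chi^\sharp=\inf_vg_v$. Since $\log\det H_t=\log\det H-t\sum\chi_i$, we must show that $-t^{-1}\log\det G_{H_t}$ tends to the sum of the weights of $\chi^\sharp|_W$.

\emph{Upper bound for the determinant.} Fix a nonzero $u\in W$. Take a log resolution of $(X,\Delta)$ and of the divisors of $u$ and the $s_i$. Cover it by finitely many polydiscs $\{|z_j|<1\}$ in which all these divisors are supported on coordinate hyperplanes. Put $|z_j|^2=e^{-x_j}$, and let $v_x$ be the monomial valuation with $v_x(z_j)=x_j$. Up to bounded factors,
\[
|u|^2=e^{-v_x(u)},\qquad B_{H_t}=e^{kt\,\varphi(v_x/t)},\qquad\mu=e^{-A(v_x)}\,dx\,d(\arg z).
\]
The contribution of the polydisc to $q_{H_t}(u)^{1/m}$ is thus comparable to
\[
\int_{\RR_{>0}^n}\exp\Big(-\frac tm\,g_{v_x/t}(u)\Big)dx .
\]
We have $g_{v_x/t}(u)\geq\chi^\sharp(u)$. This holds by definition when $x/t$ is rational, and by continuity in general. Each number $\ord_{z_j}(u)+mA_j$ is positive, because $u$ vanishes on $N$. As $\varphi$ is bounded, this gives $t\,g_{v_x/t}(u)\geq c|x|-c't$ for positive constants $c$ and $c'$. Splitting the integral where $|x|$ is a large multiple of $t$, we get
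\[
q_{H_t}(u)\leq C(1+t)^{mn}e^{-t\chi^\sharp(u)}.
\]
Apply this to a basis which diagonalises $\chi^\sharp|_W$. Lemma \ref{lem:compare} and Hadamard's inequality give the required upper bound for $\det G_{H_t}$.

\emph{Lower bound for the determinant.} Fix $\epsilon>0$. The infimum defining $\chi^\sharp$ may be taken over nontrivial valuations, since $g_{c\ord_E}(u)$ tends to the value at the trivial valuation as $c\to0$. An intersection of subspaces of $W$ is a finite intersection, and $\chi^\sharp|_W$ takes finitely many values. So there are finitely many valuations $v_p=c_p\ord_{E_p}$ such that
\[
\chi':=\min_pg_{v_p}\leq\chi^\sharp+\epsilon\quad\text{on }W .
\]
Let $(u_j)$ diagonalise $\chi'$, with weights $\lambda_j$. We claim that there is $c>0$ such that
\begin{equation}\label{eq:uniform}
q_{H_t}\Big(\sum_ja_je^{t\lambda_j/2}u_j\Big)\geq c\sum_j|a_j|^2
\end{equation}
for all large $t$ and all vectors $a$. By Lemma \ref{lem:compare}, this implies that $\det G_{H_t}\geq c'e^{-t\sum\lambda_j}$, and letting $\epsilon\to0$ finishes the proof.

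To prove the claim, choose coordinates $(z_1,z')$ near a general point of $E_p=\{z_1=0\}$. Consider the region where $z_1=e^{-tc_p/2}w$ with $\frac12\leq|w|\leq1$, and $z'$ lies in a small fixed polydisc. On this region $B_{H_t}\leq Ce^{kt\varphi(v_p)}$, and $\mu$ is comparable to $e^{-tA(v_p)}$ times Lebesgue measure in $(w,z')$. The $m$th root of the left hand side of \eqref{eq:uniform} is therefore at least a positive constant times
\[
\int\Big|\sum_ja_jf_{j,p,t}\Big|^{2/m},\qquad f_{j,p,t}(w,z')=e^{t(\lambda_j-l\varphi(v_p)-mA(v_p))/2}\,u_j(e^{-tc_p/2}w,z').
\]
Since $\lambda_j\leq g_{v_p}(u_j)$, the functions $f_{j,p,t}$ converge uniformly as $t\to\infty$. The limit $f_{j,p}$ is the leading term of $u_j$ along $E_p$ if $\lambda_j=g_{v_p}(u_j)$, and is zero otherwise.

Suppose that $\sum_ja_jf_{j,p}=0$ for every $p$. For fixed $p$, different values of $\lambda_j$ give different powers of $w$. So for each $\lambda$, the section $\sum_{\lambda_j=\lambda}a_ju_j$ has $g_{v_p}>\lambda$ for every $p$. As $(u_j)$ diagonalises $\chi'$, this forces $a=0$. Hence $\max_p\int|\sum_j a_jf_{j,p}|^{2/m}$ has a positive minimum on the sphere $|a|=1$. Uniform convergence now gives \eqref{eq:uniform}.
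\end{proof}

\chapter{K-semistability of products}\label{ch:products}
We first combine the two previous chapters to express the instability in terms of moment maps. The product theorem then reduces to a computation with tensor products.

\section{Instability and the moment map}\label{sec:moment}

\begin{theorem}[Theorem C]\label{thm:moment}
Let $(X,\Delta;L)$ be an lc polarised pair and let $\varepsilon>0$. For all sufficiently small $\delta$, all sufficiently divisible $k$ (depending on $\delta$) and all sufficiently divisible $l$ (depending on $\delta$ and $k$),
\[
\delta(\iota-\varepsilon)\leq\inf_H\|\Lambda_{\delta,k,l}(H)\|_1\leq\delta(\iota+\varepsilon).
\]
\end{theorem}

\begin{proof}
For a filtration $\chi$ of $U$, let $\sigma_l(\chi)$ denote the slope in Theorem \ref{thm:convex}(iii). The weights of $\chi^\sharp|_W$ are obtained from those of $\chi^\sharp$ by deleting $O(l^{n-1})$ of them. By \eqref{eq:bounded} we therefore have
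\begin{equation}\label{eq:sigma}
\sigma_l(\chi)=\frac{\langle\chi_{\varphi_\chi+\delta A,\,l}\rangle}{l}-\frac{\langle\chi\rangle}{k}+O(1/l),
\end{equation}
uniformly for $\chi$ in a bounded range. In particular $\sigma_l(\chi)$ tends to $S_L(\varphi_\chi+\delta A)-\langle\chi\rangle/k$.

\emph{The lower bound.} Choose a test configuration dominating $X\times\AA^1$, with function $\varphi\neq0$, such that $M\leq-(\iota-\varepsilon/2)\|\varphi\|$. For small $\delta$, the function $\varphi$ also belongs to a test configuration for $(X,L_\delta)$. For sufficiently divisible $k$, the filtration $\chi=\chi_{\varphi,k}$ of $U$ then satisfies $\varphi_\chi=\varphi$ and $|\chi|\leq k\|\varphi\|$. Moreover $\langle\chi\rangle/k$ tends to $S_{L_\delta}(\varphi)$. By \eqref{eq:sigma} and Theorem \ref{thm:adjoint}(i),
\[
\sigma_l(\chi)\leq-\delta(\iota-\varepsilon)\|\varphi\|
\]
for $\delta$, $k$ and $l$ as in the statement. Given any $H$, diagonalise $\chi$ in an $H$-orthonormal basis. Convexity along the resulting geodesic gives
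\[
\sigma_l(\chi)\geq\frac1k\tr\big(\xi\Lambda(H)\big)\geq-\|\varphi\|\,\|\Lambda(H)\|_1 .
\]
This proves the lower bound.

\emph{The upper bound.} Fix $\delta<\delta_0$, and take $k$ so divisible that Lemma \ref{lem:monotone} holds for $L_\delta$ in degree $k$ with $\eta=\delta^2$. Let $\chi$ be a filtration of $U$ with $|\chi|\leq k$. Since $\chi_{\varphi_\chi,k}\geq\chi$, the lemma applies with $\chi'=\chi_{\varphi_\chi,jk}$. Letting $j\to\infty$ gives $\langle\chi\rangle/k\leq S_{L_\delta}(\varphi_\chi)+\delta^2$. By Theorem \ref{thm:adjoint}(ii),
\begin{equation}\label{eq:pointwise}
\lim_l\sigma_l(\chi)\geq-\delta\iota-(C+1)\delta^2 .
\end{equation}

We need this bound at a single level $l$ for all $\chi$ at once. Fix an inner product $H_0$, and let $\Sigma$ be the compact set of $H_0$-self-adjoint operators of operator norm $k$. Each $\xi\in\Sigma$ defines a geodesic $H^\xi_t$ from $H_0$ and a filtration, whose slope we denote by $\sigma_l(\xi)$. By convexity,
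\[
\sigma_l(\xi)=\sup_{t>0}\frac{\cF(H^\xi_t)-\cF(H_0)}{t},
\]
so $\sigma_l$ is lower semicontinuous on $\Sigma$. By \eqref{eq:sigma} and Lemma \ref{lem:monotone} applied to $L$, there is $l_1$ such that
\[
\sigma_{jl}\geq\sigma_l-2\delta^2\quad\text{on }\Sigma
\]
for all multiples $l$ of $l_1$ and all $j\geq1$. By \eqref{eq:pointwise}, the open sets $\{\sigma_l>-\delta\iota-(C+2)\delta^2\}$ cover $\Sigma$ as $l$ runs over the multiples of $l_1$. Choose a finite subcover, and let $l$ be any common multiple of the levels which occur in it. Then
\[
\sigma_l>-c\quad\text{on }\Sigma,\qquad\text{where }c=\delta\iota+(C+4)\delta^2 .
\]

Consider the function
\[
\Psi(H)=\cF(H)+\frac ck\,d(H_0,H).
\]
For $\xi\in\Sigma$ and $t\geq0$ we have $\Psi(H^\xi_t)=\cF(H^\xi_t)+ct$. This is convex in $t$, with positive slope at infinity. So the open sets $\{\xi:\Psi(H^\xi_t)>\Psi(H_0)\}$ increase with $t$ and cover $\Sigma$. By compactness, $\Psi>\Psi(H_0)$ outside some ball around $H_0$. Hence $\Psi$ attains its minimum at some inner product $H$.

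Let $H_t$ be the geodesic from this $H$ in any direction $\xi$, and write $\|\xi\|$ for the operator norm. The triangle inequality for $d$ gives $\cF(H_t)\geq\cF(H)-ct\|\xi\|/k$ for $t>0$. By Theorem \ref{thm:convex}(i),
\[
\tr\big(\xi\Lambda(H)\big)\geq-c\,\|\xi\|\quad\text{for all }\xi .
\]
The trace norm is dual to the operator norm, so $\|\Lambda(H)\|_1\leq c$. Finally, $c\leq\delta(\iota+\varepsilon)$ when $\delta$ is small.
\end{proof}

\section{Products}\label{sec:products}
Let $(X_1,\Delta_1;L_1)$ and $(X_2,\Delta_2;L_2)$ be polarised pairs, with product $(X,\Delta;L)$. We use subscripts for objects attached to the factors.

\begin{theorem}[Theorems A and B]\label{thm:product}
The pair $(X,\Delta;L)$ is K-semistable if and only if both factors are. If both factors are lc, then $\max(\iota_1,\iota_2)\leq\iota\leq\iota_1+\iota_2$.
\end{theorem}

\begin{lemma}\label{lem:tensor}
Suppose that both factors are lc, and use the same $\delta$, $k$ and $l$ for all three pairs. For inner products $H_1$ and $H_2$ on $U_1$ and $U_2$, we have
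\[
\|\Lambda(H_1\otimes H_2)\|_1\leq\|\Lambda(H_1)\|_1+\|\Lambda(H_2)\|_1 .
\]
\end{lemma}
\begin{proof}
A product of log resolutions is a log resolution. Hence $(X,\Delta)$ is lc and
\[
N=(N_1\times X_2)\cup(X_1\times N_2).
\]
By the K\"unneth formula, $U=U_1\otimes U_2$ and $W=W_1\otimes W_2$. With product metrics, $\mu=\mu_1\otimes\mu_2$. We also have $B_{H_1\otimes H_2}=B_{H_1}B_{H_2}$ and $C_{G_1\otimes G_2}=C_{G_1}C_{G_2}$. Fubini's theorem gives
\[
T_{H_1\otimes H_2}(G_1\otimes G_2)=T_{H_1}(G_1)\otimes T_{H_2}(G_2).
\]
By uniqueness of the fixed point, $G_{H_1\otimes H_2}=G_{H_1}\otimes G_{H_2}$. Thus $\nu_{H_1\otimes H_2}=\nu_{H_1}\otimes\nu_{H_2}$ and $R(H_1\otimes H_2)=R(H_1)\otimes R(H_2)$. It follows that
\[
\Lambda(H_1\otimes H_2)=\Lambda(H_1)\otimes R(H_2)+\frac{I}{\dim U_1}\otimes\Lambda(H_2).
\]
The trace norm is multiplicative on tensor products, and both $R(H_2)$ and $I/\dim U_1$ have trace norm one.
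\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $(\cX_1,\cL_1)$ be a test configuration for the first factor. Then $(\cX_1\times X_2,\cL_1+L_2)$ is a test configuration for the product. Its filtration is that of $\cX_1$ tensored with a trivial filtration, so it has the same norm and the same invariant $e$. Expand \eqref{eq:M} by the binomial theorem. The class $K_2$ contributes $-\kappa_2e$ to the first term, and $\kappa=\kappa_1+\kappa_2$. So the two test configurations have the same invariant $M$. Hence $\iota\geq\iota_1$, and likewise $\iota\geq\iota_2$. In particular, the factors of a K-semistable product are K-semistable.

Now suppose that both factors are lc, and let $\varepsilon>0$. Choose $\delta$, then $k$, then $l$, so that Theorem \ref{thm:moment} holds for all three pairs. By Lemma \ref{lem:tensor},
\[
\delta(\iota-\varepsilon)\leq\inf_{H_1,H_2}\|\Lambda(H_1\otimes H_2)\|_1\leq\delta(\iota_1+\varepsilon)+\delta(\iota_2+\varepsilon).
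\]
Therefore $\iota\leq\iota_1+\iota_2$. If both factors are K-semistable, they are lc by Proposition \ref{prop:lc} and $\iota_1=\iota_2=0$. So $\iota=0$, and the product is K-semistable.
\end{proof}

\begin{corollary}
Let $(Y,\Delta_Y;L_Y)$ be a polarised pair. Let $f\colon X\to Y$ be a finite surjective morphism from a product $(X,\Delta;L)$ of K-semistable pairs, such that $K_X+\Delta=f^*(K_Y+\Delta_Y)$ and $L=f^*L_Y$. Then $(Y,\Delta_Y;L_Y)$ is K-semistable. In particular, the symmetric powers of a K-semistable normal polarised variety of dimension at least two are K-semistable.
\end{corollary}
\begin{proof}
Normalising a test configuration of $Y$ in $\CC(X)(\tau)$ gives a test configuration of $X$. By the Hurwitz formula, the log canonical divisor in \eqref{eq:M} pulls back to its counterpart upstairs. All intersection numbers are multiplied by $\deg f$, so $M$ is unchanged. For the last statement, the quotient map onto the symmetric power is \'etale in codimension one.
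\end{proof}

\chapter{Further directions}

\section{K-stability and K-polystability}
We expect the product theorem to hold for K-stability and K-polystability as well. Even for manifolds this does not follow from the existence theory for cscK metrics, in view of Liu's example \cite{Liu}. Our argument passes to a limit in which equality cases are lost. For K-stability, one natural step would be to show that a test configuration with $M=0$ on a K-semistable product restricts to one with $M=0$ on every slice $X_1\times\{x_2\}$. Uniform K-stability of products of singular pairs is not settled here either.

\section{An algebraic proof}
Chapter \ref{ch:adjoint} and Lemma \ref{lem:monotone} reduce the product theorem to an inequality between mean weights on finite dimensional vector spaces. Hermitian geometry enters only in showing that this inequality is preserved by tensor products. An algebraic proof of that step would remove all analysis from the argument.

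\appendix
\chapter{Appendix}

\section{Proof of Lemma \ref{lem:monotone}}
Fix local coordinates at a smooth point of $X$, and let $\operatorname{in}(s)\in\ZZ^n$ be the lexicographically smallest exponent in the Taylor series of a section $s$. Let $\Gamma_l$ be the set of values of $\operatorname{in}$ on $H^0(X,lP)\setminus\{0\}$. A subspace of dimension $r$ gives exactly $r$ values. By \cite[Theorem A]{LM}, there is a convex body $\Omega$ of volume $P^n/n!$ with $\Gamma_l\subset l\Omega$. By Riemann--Roch, $\Gamma_l$ therefore contains all but $o(l^n)$ of the lattice points of $l\Omega$. Consequently the set
\[
\Gamma_l^\circ=\big\{b\in\ZZ^n:b+\{-1,0,1\}^n\subset\Gamma_l\big\}
\]
contains all but $o(l^n)$ points of $\Gamma_l$.

Add $l$ to $\chi$ and $jl$ to $\chi'$, so that both are nonnegative and $\chi\leq2l$. For $b\in\Gamma_l$ put
\[
g(b)=\max\{\chi(s):\operatorname{in}(s)=b\},
\]
and define $g'$ on $\Gamma_{jl}$ in the same way. The number of $b$ with $g(b)\geq\lambda$ is $\dim\{\chi\geq\lambda\}$. So the values of $g$ are the weights of $\chi$, and similarly for $g'$.

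For $x\in\ZZ^n$ and $0\leq i<j$, let
\[
b_i(x)=\Big\lfloor\frac{x+(i,\dots,i)}{j}\Big\rfloor ,
\]
rounding each coordinate down. Hermite's identity says that $\sum_ib_i(x)=x$. Let $\Gamma'$ be the set of $x$ for which every $b_i(x)$ lies in $\Gamma_l$. Multiplying sections, we see that $\Gamma'\subset\Gamma_{jl}$ and that
\[
g'(x)\geq\sum_ig(b_i(x))\qquad(x\in\Gamma').
\]
For each $i$ and each $b\in\Gamma_l^\circ$, there are exactly $j^n$ points $x$ with $b_i(x)=b$. All of them lie in $\Gamma'$, since the points $b_0(x),\dots,b_{j-1}(x)$ differ by at most one in each coordinate. Hence
\[
\sum_{\Gamma_{jl}}g'\geq j^{n+1}\sum_{\Gamma_l^\circ}g\geq j^{n+1}\Big(\sum_{\Gamma_l}g-o(l^{n+1})\Big).
\]
The error term depends only on $l$. By Riemann--Roch, $\#\Gamma_{jl}=(1+o(1))\,j^n\,\#\Gamma_l$ as $l\to\infty$, uniformly in $j$. Dividing by $jl\,\#\Gamma_{jl}$ proves the lemma. \qed

\begin{thebibliography}{99}

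\bibitem{Berman} R.~Berman. Relative K\"ahler--Ricci flows and their quantization. \emph{Anal. PDE}, 6:131--180, 2013.

\bibitem{Bern} B.~Berndtsson. Positivity of direct image bundles and convexity on the space of K\"ahler metrics. \emph{J. Differential Geom.}, 81:457--482, 2009.

\bibitem{BP} B.~Berndtsson and M.~P\u{a}un. Bergman kernels and the pseudoeffectivity of relative canonical bundles. \emph{Duke Math. J.}, 145:341--378, 2008.

\bibitem{Birkar} C.~Birkar. Existence of log canonical flips and a special LMMP. \emph{Publ. Math. IH\'ES}, 115:325--368, 2012.

\bibitem{BlJ} H.~Blum and M.~Jonsson. Thresholds, valuations, and K-stability. \emph{Adv. Math.}, 365:107062, 2020.

\bibitem{BHJ} S.~Boucksom, T.~Hisamoto, and M.~Jonsson. Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs. \emph{Ann. Inst. Fourier}, 67:743--841, 2017.

\bibitem{BJ} S.~Boucksom and M.~Jonsson. On the Yau--Tian--Donaldson conjecture for weighted cscK metrics. Preprint, 2025.

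\bibitem{CC} X.~Chen and J.~Cheng. On the constant scalar curvature K\"ahler metrics II: existence results. \emph{J. Amer. Math. Soc.}, 34:937--1009, 2021.

\bibitem{CVZ} M.~Christandl, P.~Vrana, and J.~Zuiddam. Universal points in the asymptotic spectrum of tensors. \emph{J. Amer. Math. Soc.}, 36:31--79, 2023.

\bibitem{CP} G.~Codogni and Z.~Patakfalvi. Positivity of the CM line bundle for families of K-stable klt Fano varieties. \emph{Invent. Math.}, 223:811--894, 2021.

\bibitem{DZ} T.~Darvas and K.~Zhang. A YTD correspondence for constant scalar curvature metrics. Preprint, 2025.

\bibitem{Don09} S.~Donaldson. Some numerical results in complex differential geometry. \emph{Pure Appl. Math. Q.}, 5:571--618, 2009.

\bibitem{HPS} C.~Hacon, M.~Popa, and C.~Schnell. Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u{a}un. \emph{Contemp. Math.}, 712:143--195, 2018.

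\bibitem{HX} C.~Hacon and C.~Xu. Existence of log canonical closures. \emph{Invent. Math.}, 192:161--195, 2013.

\bibitem{Iso} A.~Isopoussu. \emph{K-stability of relative flag varieties}. PhD thesis, University of Cambridge, 2015. arXiv:1307.7638.

\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic geometry}, Lecture Notes in Math. 732, pages 233--243. Springer, 1979.

\bibitem{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{Laz} R.~Lazarsfeld. \emph{Positivity in algebraic geometry I, II}. Springer, 2004.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}. Convex bodies associated to linear series. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:783--835, 2009.

\bibitem{LX} C.~Li and C.~Xu. Special test configuration and K-stability of Fano varieties. \emph{Ann. of Math.}, 180:197--232, 2014.

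\bibitem{Liu} J.~Liu. Disproof of the Yau--Tian--Donaldson conjecture. arXiv:2608.19301, 2026.

\bibitem{Odaka} Y.~Odaka. The GIT stability of polarized varieties via discrepancy. \emph{Ann. of Math.}, 177:645--661, 2013.

\bibitem{Pap} T.~S.~Papazachariou. An algebraic comparison of $\widehat{\mathrm K}$-stability and $\mathrm K^\beta$-stability. arXiv:2609.15333, 2026.

\bibitem{PW} J.~Park and J.~Won. K-stability of smooth del Pezzo surfaces. \emph{Math. Ann.}, 372:1239--1276, 2018.

\bibitem{PT} M.~P\u{a}un and S.~Takayama. Positivity of twisted relative pluricanonical bundles and their direct images. \emph{J. Algebraic Geom.}, 27:211--272, 2018.

\bibitem{Ross} J.~Ross. Unstable products of smooth curves. \emph{Invent. Math.}, 165:153--162, 2006.

\bibitem{RTZ} Y.~Rubinstein, G.~Tian, and K.~Zhang. Basis divisors and balanced metrics. \emph{J. Reine Angew. Math.}, 778:171--218, 2021.

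\bibitem{TZ} G.~Tian and K.~Zhang. On the geometry of K-semistable manifolds. arXiv:2612.01921, 2026.

\bibitem{Tru} A.~Trusiani. A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations. arXiv:2605.30063, 2026.

\bibitem{Tsuji} H.~Tsuji. Dynamical construction of K\"ahler--Einstein metrics. \emph{Nagoya Math. J.}, 199:107--122, 2010.

\bibitem{Zhuang} Z.~Zhuang. Product theorem for K-stability. \emph{Adv. Math.}, 371:107250, 2020.

\end{thebibliography}
\end{document}
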